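\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\f}{\mathtt f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Stability of Carnot-Carath\'eodory distances]{Stability of Carnot-Carath\'eodory distances under uniform convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sub-Finsler geometry; continuous vector fields; degree; accessibility}

\begin{document}

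\begin{abstract}
Consider continuous vector fields whose controlled trajectories are unique. We prove that their Carnot-Carath\'eodory distance is locally stable under uniform convergence of the fields and of the norms if and only if it induces the manifold topology. No Lipschitz bound is imposed on the limit or on the approximating fields. Among moduli of continuity, the result holds exactly for the Osgood ones. We also characterize when the convergence is uniform on all compact sets.

The proof rests on a degree theorem for orbit maps of path-connected transformation groups. The same theorem implies that accessibility is $C^1$-open among partially hyperbolic diffeomorphisms, in every center dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family of vector fields, together with a norm on the coefficients, defines a length distance. We ask for which families this distance is stable when the data are perturbed in the uniform topology. The question comes up in computing tangent and asymptotic cones, and in approximating a singular structure by regular ones.

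For smooth bracket-generating limits, see \cite[Section 3]{DV} and \cite[Section 11.7]{LD}. The most general answer known to us is due to Antonelli, Le Donne and Nicolussi Golo \cite[Theorem 1.4]{ALN}. They prove local uniform convergence of the distances under three assumptions. The limit fields are Lipschitz. The approximating fields are locally equi-Lipschitz. Finally, the limit is \emph{essentially non-holonomic}: from every point, some composition of $\dim M$ flows has nonzero degree on a ball of arbitrarily small times. If the limit distance is complete, they obtain uniform convergence on compact sets. Recently, Eriksson-Bique and Le Donne \cite{EL} proved a convergence result within an explicit non-Lipschitz family, under uniform oscillation bounds.

We weaken the first assumption to uniqueness of trajectories and drop the second. We replace both the third assumption and completeness by conditions that are necessary and sufficient.

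\medskip
Let $M$ be a connected smooth manifold of dimension $m\ge1$, and let $\E$ be a finite-dimensional normed space. A \emph{continuous structure} $\f$ is a continuous section of $\E^*\otimes TM$. A \emph{continuously varying norm} is a continuous function $N:M\times\E\to[0,\infty)$ that is a norm on each fiber. An \emph{$\f$-trajectory} with control $u\in L^\infty([0,1];\E)$ is an absolutely continuous curve $\gamma:[0,1]\to M$ with $\gamma'=\f(\gamma)u$ almost everywhere. Its \emph{length} is $\int_0^1N(\gamma,u)\,dt$. The \emph{CC distance} $d_{(\f,N)}(p,q)\in[0,\infty]$ is the infimum of the lengths of the trajectories from $p$ to $q$.

We write $(\f_n,N_n)\to(\f,N)$ when continuous structures and norms converge uniformly on compact sets. Nothing else is required of the $\f_n$.

\begin{definition}
A continuous structure \emph{has uniqueness} if every trajectory is determined by its control and its initial point. It is \emph{topologically non-holonomic} if, for every connected open $W\subset M$ and every $p\in W$, the end points of the trajectories that start at $p$ and stay in $W$ are dense in $W$.
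\end{definition}

For a distance $d$ inducing the manifold topology, set
\[
d^*(p,q):=\sup_\varphi|\varphi(p)-\varphi(q)|\le d(p,q),
\]
where $\varphi:M\to\R$ ranges over the functions that are $1$-Lipschitz for $d$ and locally constant outside some compact set. The following is our main result.

\begin{theorem}\label{main}
Let $\hat\f$ be a continuous structure that has uniqueness, let $\hat N$ be a continuously varying norm, and let $d:=d_{(\hat\f,\hat N)}$. Given a sequence $(\f_n,N_n)\to(\hat\f,\hat N)$, write $d_n:=d_{(\f_n,N_n)}$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\hat\f$ is topologically non-holonomic.
\item $d$ is finite and induces the manifold topology.
\item $d$ is finite and, for every such sequence, each point has a neighborhood $U$ such that $d_n\to d$ uniformly on $U\times U$.
\end{enumerate}
When these conditions hold, we also have the following.
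\begin{enumerate}[label=(\roman*)]
\item For every such sequence and all $p_n\to p$, $q_n\to q$,
\[
d^*(p,q)\le\liminf_n d_n(p_n,q_n)\le\limsup_n d_n(p_n,q_n)\le d(p,q).
\]
\item $d_n\to d$ uniformly on compact subsets of $M\times M$ for every such sequence if and only if $d^*=d$.
\item If $d$ is complete, then $d^*=d$, and $(M,d_n,x)\to(M,d,x)$ in the pointed Gromov--Hausdorff sense for every $x\in M$.
\end{enumerate}
\end{theorem}

The implication (a)$\Rightarrow$(b) is a Chow--Rashevskii theorem without brackets: local approximate controllability, with no bound on lengths, yields exact controllability by short trajectories. Uniqueness holds for Lipschitz, log-Lipschitz and, more generally, Osgood structures. For every concave modulus of continuity that fails Osgood's condition, (b)$\Rightarrow$(c) is false, see Proposition~\ref{osgood}. For Lipschitz limits, (a)--(c) are also equivalent to essential non-holonomicity, see Proposition~\ref{lip}. Thus that hypothesis of \cite{ALN} turns out to be necessary, while the equi-Lipschitz bound is superfluous. We do not obtain a rate of convergence.

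\medskip
We now outline the proof. As in \cite{ALN}, the distances are equicontinuous once there is a compact family of short trajectories whose end points cover a neighborhood with nonzero degree. There such a family is assumed to exist, and our task is to produce it. Differentiation is not available, and finitely many parameters may fill an open set in the manner of a Peano curve, without covering it stably.

We therefore work in the group generated by the flows and study the homology of its short elements, localized over points of $M$. If all local classes die after a slight increase of length, they trivially form locally constant systems. If one survives, we use it to build a family of short elements over a ball $W$ whose fibers are connected, in a weak sense, at a controlled length. The key step is that any disconnection would give a nontrivial finite covering of $W$. This family trivializes the local homology in all dimensions. In both cases a Mayer--Vietoris induction produces a class of nonzero degree, see Theorem~\ref{degree}.

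Transporting local homology along paths, to show that it is locally constant, is an idea of Bryant \cite{Br}. In his setting all paths are available, whereas here only horizontal ones are, and their length must be controlled. A precedent for the degree theorem, inside Lie groups, is Goto's proof of Yamabe's theorem \cite{Go}.

\medskip
The degree theorem also has global consequences. Call a continuous vector field \emph{uniquely integrable} if its integral curves are determined by their initial points, in both time directions.

\begin{theorem}[Stability of controllability]\label{control}
Let $M$ be compact, and let $X_1,\dots,X_k$ be uniquely integrable continuous vector fields whose flows generate a transitive group. Then the same is true of all uniquely integrable continuous fields $X_1',\dots,X_k'$ that are uniformly close enough to $X_1,\dots,X_k$.
\end{theorem}

\begin{corollary}\label{access}
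Accessibility is a $C^1$-open property among partially hyperbolic diffeomorphisms of a closed connected manifold.
\end{corollary}

For $C^1$ fields, stability of controllability goes back to Sussmann \cite{Su}. Corollary~\ref{access} was proved by Didier \cite{Di} in center dimension one and by Avila and Viana \cite{AV} in center dimension two. The general case is recorded as a conjecture in, e.g., \cite{Ul}.

Section~\ref{sec:degree} contains the degree theorem, Section~\ref{sec:limits} the proof of Theorem~\ref{main}, and Section~\ref{sec:examples} the examples and applications.

\section{The degree of the orbit map}\label{sec:degree}

This section is purely topological. After setting up local homology, we construct the family with connected fibers in Section~\ref{sub:fibers}. We use it in Section~\ref{sub:cells} to extend and to kill classes on cells, and we conclude in Section~\ref{sub:proof}. Homology is singular, with coefficients in $\Z_2$.

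\subsection{Filtered actions and local homology}

\begin{definition}[Filtration]
Let a topological group $G$ act continuously on a topological manifold $M$ of dimension $m\ge1$. A \emph{filtration} is an increasing family $(G_t)_{t>0}$ of path-connected subsets of $G$ containing $1$ such that
\[
G_t^{-1}=G_t,\qquad G_sG_t\subset G_{s+t},
\]
and such that every neighborhood of every $x\in M$ contains $G_\eps x$ for some $\eps>0$. A set $A\subset M$ is \emph{locally invariant} if for every $x\in A$ there is $\eps>0$ with $G_\eps x\subset A$.
\end{definition}

Throughout the section we fix a filtered action and assume:
\begin{equation}\tag{T}\label{T}
\text{every locally closed, locally invariant subset of $M$ is open.}
\end{equation}
We fix $o\in M$ and let $E(g):=go$ be the orbit map.

\begin{theorem}\label{degree}
For every $\eps>0$, the map
\[
E_*:H_m(G_\eps,G_\eps\setminus E^{-1}(o))\to H_m(M,M\setminus\{o\})\cong\Z_2
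\]
is surjective.
\end{theorem}

For the proof, we refine the topology of each $G_t$ by declaring open the path components of its open subsets. The new topology is locally path-connected, and it admits the same continuous maps from locally path-connected spaces as the old one. So singular homology is unchanged, and the inclusions, the inversions and the products $G_s\times G_t\to G_{s+t}$ remain continuous.

For compact $K\subset M$, put
\[
h^t(K)=\bigoplus_jh^t_j(K):=\bigoplus_jH_j(G_t,G_t\setminus E^{-1}(K)),
\]
and write $h^t(x)$ for $h^t(\{x\})$. There are restrictions $\alpha\mapsto\alpha|_{K'}$ for $K'\subset K$, and natural maps $h^s\to h^t$ for $s\le t$. We denote a class and its image in $h^t$ by the same symbol, and we specify in which $h^t$ an equality holds. Left multiplication by $g\in G_s$ induces $g_*:h^t(K)\to h^{t+s}(gK)$.

We use two standard facts, cf.\ \cite[Lemma 3.27]{Ha}. First, there is a Mayer--Vietoris sequence
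\begin{equation}\label{MV}
h^t_{j+1}(K\cap K')\xrightarrow{\ \delta\ }h^t_j(K\cup K')\to h^t_j(K)\oplus h^t_j(K')\to h^t_j(K\cap K'),
\end{equation}
and $E_*$ maps it to the corresponding sequence for $H_*(M,M\setminus\,\cdot\,)$. Second, since chains have compact carriers,
\begin{equation}\label{cont}
h^t(K)=\varinjlim h^t(K'),\qquad K'\text{ a compact neighborhood of }K.
\end{equation}

A \emph{section} of $h^t$ over an open set $V$ is a map $x\mapsto\sigma(x)\in h^t(x)$ that, near each point of $V$, is obtained by restricting one class on a compact neighborhood of that point. By \eqref{cont}, every class on $K$ extends to a section near $K$, and two sections that agree at a point agree near it.

\begin{lemma}[Transport]\label{transport}
Let $\sigma$ be a section of $h^t$ over $V$, and let $x\in M$, $s>0$. The map
\[
g\mapsto g^{-1}_*\sigma(gx)\in h^{t+s}(x)
\]
is locally constant on $\{g\in G_s:gx\in V\}$.
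\end{lemma}

\begin{proof}
Near $g_0x$, the section comes from a class in $h^t(K)$, with $K$ a neighborhood of $g_0x$. Every $g_1$ near $g_0$ is joined to $g_0$ by a path $g_\tau$ in $G_s$ with $g_\tau x\in K$. Left multiplication by $g_\tau^{-1}$ is then a homotopy of maps of pairs
\[
(G_t,G_t\setminus E^{-1}(K))\to(G_{t+s},G_{t+s}\setminus E^{-1}(x)).\qedhere
\]
\end{proof}

\subsection{A family with connected fibers}\label{sub:fibers}

Let $\Omega_t(x):=G_t\cap E^{-1}(x)$. We write $u\sim_tv$ if $u$ and $v$ lie in the same fiber $\Omega_t(x)$ and every clopen subset of this fiber that contains $u$ also contains $v$. This equivalence relation is preserved by continuous maps between fibers. In particular, if $g\in G_s$ and $u,u',v,v'\in\Omega_t(x)$, then
\begin{equation}\label{sim}
u\sim_tu'\Rightarrow gu\sim_{t+s}gu',\qquad
u\sim_tu',\ v\sim_tv'\Rightarrow u^{-1}v\sim_{2t}u'^{-1}v'.
\end{equation}

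\begin{proposition}\label{core}
Suppose that $h^r(y)\to h^{4r}(y)$ is not zero. Then there are an open coordinate ball $W\ni y$, a space $Z$, and a continuous map $\iota:Z\to G_r$ such that $F:=E\circ\iota$ is a closed map of $Z$ onto $W$ and
\[
F(z)=F(w)\quad\Longrightarrow\quad\iota(z)\sim_{15r}\iota(w).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of $Z$.}
Take $\theta\in h^r(y)$ that is nonzero in $h^{4r}(y)$. There are a finite $\Delta$-complex $P$, a subcomplex $P_0$, a class $\xi\in H_*(P,P_0)$, and a continuous map $\iota:P\to G_r$ such that $\theta=\iota_*\xi$ and $F:=E\circ\iota$ omits $y$ on $P_0$. Choose an open coordinate ball $W\ni y$ disjoint from $F(P_0)$.

The components $Z$ of $F^{-1}(W)$ are open and path-connected. Since $P$ is compact, each restriction $F:Z\to W$ is closed and has compact fibers, which we denote by $Z_x$. For compact $K\subset W$, excision gives
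\[
H_*(P,P\setminus F^{-1}(K))=\bigoplus_ZH_*(Z,Z\setminus F^{-1}(K)).
\]
Pushing forward the components of $\xi$, we obtain sections $\sigma_Z$ of $h^r$ over $W$ with $\theta=\sum_Z\sigma_Z(y)$. Fix $Z$ such that $\sigma:=\sigma_Z$ satisfies $\sigma(y)\ne0$ in $h^{4r}(y)$. Every value $\sigma(x)$ is represented by a chain in $\iota(Z)$. From now on we write $z$ for $\iota(z)$ in products and in the relations $\sim_t$.

For a clopen set $C\subset\Omega_{4r}(y)$, let $\sigma_C$ be the image of $\sigma(y)$ in $H_*(G_{4r},G_{4r}\setminus C)$. We claim that there is $z_0\in Z_y$ such that
\begin{equation}\label{z0}
\sigma_C\ne0\quad\text{for every clopen set }C\ni\iota(z_0).
\end{equation}
Otherwise, the compact set $\iota(Z_y)$ is covered by finitely many clopen sets with $\sigma_C=0$. We may take them disjoint, since the vanishing passes to subsets. The complement of their union misses $\iota(Z)$, so $\sigma_C=0$ for it too. By Mayer--Vietoris, $h^{4r}(y)$ splits as a direct sum over this partition. Hence $\sigma(y)=0$ in $h^{4r}(y)$, a contradiction.

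\smallskip
\emph{Step 2: short translations preserve $Z$.}
Let $x\in W$, and let $0<\eps\le r$ satisfy $G_\eps x\subset W$. We claim that
\begin{equation}\label{short}
\text{for all $g\in G_\eps$ and $z\in Z_x$ there is $z'\in Z_{gx}$ with $z'\sim_{7r}gz$.}
\end{equation}
Put $\hat g:=gzz_0^{-1}$, so that $\hat gy=gx$. Let $z_\tau$ be a path in $Z$ from $z_0$ to $z$, and let $g_\tau$ be a path in $G_\eps$ from $1$ to $g$. The path $z_\tau z_0^{-1}$, followed by $g_\tau zz_0^{-1}$, joins $1$ to $\hat g$ in $G_{3r}$. Each of its elements maps $y$ into $W$. Lemma~\ref{transport} therefore gives
\[
\sigma(y)=\hat g^{-1}_*\sigma(gx)\quad\text{in }h^{4r}(y).
\]
The right-hand side is represented by a chain in $\hat g^{-1}\iota(Z)$, and this set meets $\Omega_{4r}(y)$ in $\hat g^{-1}\iota(Z_{gx})$. By \eqref{z0}, every clopen set containing $\iota(z_0)$ meets $\hat g^{-1}\iota(Z_{gx})$. These clopen sets are closed under finite intersections, and $Z_{gx}$ is compact. So there is $z'\in Z_{gx}$ with $\hat g^{-1}z'\sim_{4r}z_0$. Multiplying by $\hat g$ gives \eqref{short}.

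\smallskip
\emph{Step 3: a finite covering of $W$.}
Let $\Lambda$ be the indicator function of a clopen subset of $\Omega_{14r}(o)$. On the closed subset $\{(w,z):F(w)=F(z)\}$ of $Z\times Z$, define the locally constant function
\[
\beta(w,z):=\Lambda(w^{-1}z).
\]
Say that $z,z'\in Z_x$ have the same \emph{type} if $\beta(z,\cdot)=\beta(z',\cdot)$ and $\beta(\cdot,z)=\beta(\cdot,z')$ on $Z_x$. Since $Z_x$ is compact, the types form a finite clopen partition of it. Let $\nu(x)$ be their number.

Fix $x\in W$, with types $C_1,\dots,C_{\nu(x)}$. The function $\beta$ is constant on each compact set $C_i\times C_j$. Hence there are disjoint open sets $O_i\supset C_i$ in $Z$ such that $\beta$ is constant on $O_i\times O_j$, where it is defined. As $F$ is closed, $x$ has an open neighborhood $V$ with $F^{-1}(V)\subset\bigcup_iO_i$. For $x'\in V$, all points of $Z_{x'}\cap O_i$ have the same type. Thus $\nu(x')\le\nu(x)$, and equality forces the sets $Z_{x'}\cap O_i$ to be nonempty and to be exactly the types over $x'$. In particular, each set $\{\nu\ge j\}$ is closed in $W$.

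Next, for $g\in G_\eps$ as in Step 2, choose a map $z\mapsto z'$ from $Z_x$ to $Z_{gx}$ as in \eqref{short}. By \eqref{sim},
\[
w'^{-1}z'\sim_{14r}(gw)^{-1}(gz)=w^{-1}z,
\]
so $\beta(w',z')=\beta(w,z)$. Points of different types therefore have images of different types, and $\nu(gx)\ge\nu(x)$. Hence $\{\nu\ge j\}$ is locally invariant, and it is open by \eqref{T}. It follows that $\nu$ is constant on $W$. Since $z_0\in Z_y$, the constant is positive, and $F$ is onto $W$.

Let $\widetilde W$ be the quotient of $Z$ obtained by collapsing each type to a point. With $V$ and $O_i$ as above, $F$ restricts to a closed surjection $O_i\cap F^{-1}(V)\to V$ whose fibers are types. So $\widetilde W\to W$ is a covering with $\nu$ sheets. But $\widetilde W$ is connected, because $Z$ is, and $W$ is simply connected. Thus $\nu=1$, and $\beta(w,z)=\beta(z,z)=\Lambda(1)$ whenever $F(w)=F(z)$.

Since $\Lambda$ was arbitrary, $w^{-1}z\sim_{14r}1$. Multiplying by $w$ gives $z\sim_{15r}w$.
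\end{proof}

\subsection{Extension and vanishing on cells}\label{sub:cells}

\begin{definition}
A pair $s<s'$ is \emph{good} on an open set $W$ if the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item For every $x\in W$ and $a\in h^s(x)$, there is a section $\sigma$ of $h^{s'}$ over $W$ with $\sigma(x)=a$.
\item A section of $h^s$ over a connected open subset of $W$ that vanishes at one point vanishes identically in $h^{s'}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{good}
For all $\eps>0$ and $n\in\N$, there are $0<s_0<\dots<s_n\le\eps$, a point $y\in G_{s_0}o$, and a coordinate ball $W\ni y$ on which all the pairs $(s_i,s_{i+1})$ are good.
\end{lemma}

\begin{proof}
Let $r_i:=4^ir_0$, with $(18n+1)r_n\le\eps$. If all the maps $h^{r_i}(x)\to h^{r_{i+1}}(x)$, with $i<n$ and $x\in M$, are zero, take $s_i=r_i$, $y=o$, and any coordinate ball $W\ni o$.

Otherwise, Proposition~\ref{core} applies with some $r=r_i$ and some $y$, and $y\in G_ro$ because $h^r(y)\ne0$. We show that $(s,s+18r)$ is good on the resulting ball $W$ for every $s>0$. Then $s_j:=r+18jr$ has the required properties.

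Let $\sigma$ be a section of some $h^t$ over an open set $V\subset W$. By Lemma~\ref{transport}, $g\mapsto g_*^{-1}\sigma(go)$ is locally constant on $G_{15r}\cap E^{-1}(V)$. It is therefore constant on the classes of $\sim_{15r}$. Hence
\[
T\sigma(x):=z_*^{-1}\sigma(x)\in h^{t+15r}(o),\qquad z\in Z_x,
\]
does not depend on $z$. Since $F$ is a closed surjection, $T\sigma$ is locally constant on $V$. Moreover,
\begin{equation}\label{triv}
\sigma(x)=z_*T\sigma(x)\quad\text{in }h^{t+16r}(x),\qquad\text{for every }z\in Z_x.
\end{equation}
This proves (G2).

For (G1), let $a\in h^s(x_0)$, pick $w\in Z_{x_0}$, and set $b:=w_*^{-1}a\in h^{s+r}(o)$. Given $x\in W$ and $z\in Z_x$, extend $z_*b$ to a section $\sigma_z$ of $h^{s+2r}$ near $x$. Then $T\sigma_z=b$ at $x$, hence near $x$. By \eqref{triv}, $z'_*b=\sigma_z(x')$ in $h^{s+18r}(x')$ for all $x'$ near $x$ and all $z'\in Z_{x'}$. So $z'_*b$ depends only on $F(z')$ and defines a section of $h^{s+18r}$ over $W$. Its value at $x_0$ is $a$.
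\end{proof}

Fix $W$ and $s_0<\dots<s_n$ as in Lemma~\ref{good}. We say that a statement about classes in $h^{s_i}$ holds \emph{after a bounded delay} if it holds in $h^{s_{i+j}}$, where $j$ depends only on $m$, provided $i+j\le n$. We omit the superscripts when using this convention.

\begin{lemma}\label{cells}
Let $B\subset W$ be homeomorphic to $[0,1]^l$, with $l\le m$, and let $p\in B$. After a bounded delay,
\begin{enumerate}[label=(\roman*)]
\item every $a\in h(p)$ extends to a class in $h(B)$;
\item every $\alpha\in h(B)$ with $\alpha|_p=0$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $l$, the case $l=0$ being trivial. Write $B=B'\times[0,1]$, and let $p'\in B'$ be the first coordinate of $p$. We call $B'\times\{\tau\}$ a slice, and $B'\times I$ a slab when $I$ is a closed interval. The inductive hypothesis will be applied to all slices simultaneously, so their number does not affect the delay.

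(i) By (G1), $a$ extends to a section $\sigma$ over $W$. By induction, each $\sigma(p',\tau)$ extends to its slice. By \eqref{cont}, it extends further to a thin slab, and the extension agrees with $\sigma$ along the part of $\{p'\}\times[0,1]$ in that slab. By compactness, we can cut $B$ into consecutive slabs, each carrying such a class.

The classes on two adjacent slabs agree at one point of the common slice. By induction, they agree on the whole slice after a bounded delay. Let $K$ and $K'$ be the unions of the odd and of the even slabs. Then \eqref{MV} glues the classes to a class on $B$ that extends $a$.

(ii) By (G2), after one step $\alpha$ vanishes at every point of $B$. By induction, after a bounded delay it vanishes on every slice. By \eqref{cont}, it then vanishes on each slab of a fine subdivision. With $K,K'$ as above, \eqref{MV} gives $\alpha=\sum_i\delta\beta_i$, where $\beta_i$ is a class on the $i$-th dividing slice.

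After a bounded delay, each $\beta_i$ extends to $B$. Indeed, we extend its value at one point by (i), and the extension agrees with $\beta_i$ on the slice by induction. Restrict this extension to the slabs preceding the $i$-th dividing slice, and take $0$ on the other slabs. This is an element of $h(K)\oplus h(K')$ whose image in $h(K\cap K')$ is $\beta_i$. Hence $\delta\beta_i=0$, and $\alpha=0$.
\end{proof}

\subsection{Classes of nonzero degree}\label{sub:proof}

\begin{proof}[Proof of Theorem~\ref{degree}]
Apply Lemma~\ref{good} with $\eps/2$ and with $n=n(m)$ large enough for all the delays below. By \eqref{T}, the set $\{o\}$ is not locally invariant. So $G_{s_0}o$ contains a point $y'\ne y$. In the coordinates of $W$, choose a closed round ball $D$ centered at $y$ that misses $y'$, and a chain of equators
\[
\partial D=S^{m-1}\supset S^{m-2}\supset\dots\supset S^0.
\]
For $j=1,\dots,m$, we construct after a bounded delay a class $\alpha_j\in h_j(S^{m-j})$ with $E_*\alpha_j\ne0$ in $H_j(M,M\setminus S^{m-j})$.

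Since $S^{m-1}$ separates $y$ from $y'$, we can take for $\alpha_1$ the class of a path in $G_{s_0}$ whose image under $E$ joins these points.

Suppose that $\alpha_j$ is given, with $j<m$, and pick $p\in S^{m-j-1}$. By Lemma~\ref{cells}(i), $\alpha_j|_p$ extends to a class in $h_j(D)$. Since $H_j(M,M\setminus D)=0$, subtracting the restriction of this class from $\alpha_j$ does not change $E_*\alpha_j$. So we may assume $\alpha_j|_p=0$. By Lemma~\ref{cells}(ii), $\alpha_j$ then vanishes on both closed hemispheres bounded by $S^{m-j-1}$. By \eqref{MV}, $\alpha_j=\delta\alpha_{j+1}$ for some $\alpha_{j+1}\in h_{j+1}(S^{m-j-1})$. Naturality gives $E_*\alpha_{j+1}\ne0$.

Finally, restricting $\alpha_m$ to one of the two points $x$ of $S^0$ gives $\alpha\in h_m^{\eps/2}(x)$ with $E_*\alpha\ne0$. In particular $x=go$ for some $g\in G_{\eps/2}$. As $g$ acts by a homeomorphism, $g_*^{-1}\alpha\in h^\eps_m(o)$ has nonzero image under $E_*$.
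\end{proof}

\begin{corollary}[Stable values]\label{stable}
For every $\eps>0$ there are a compact set $C\subset G_\eps$ and a neighborhood $V$ of $o$ such that $V\subset E'(C)$ for every continuous $E':C\to M$ that is uniformly close enough to $E|_C$.
\end{corollary}

\begin{proof}
Decreasing $\eps$, assume that $G_\eps o$ lies in a chart $\R^m$ centered at $o=0$. Let $c$ be a relative cycle given by Theorem~\ref{degree}, and let $C$ be its carrier. There is $\rho>0$ with $|E|\ge2\rho$ on the carrier of $\partial c$. If $|E'-E|<\rho$ and $|x|<\rho$, the linear homotopy from $E$ to $E'-x$ keeps $\partial c$ away from $0$. So $(E'-x)_*c\ne0$ in $H_m(\R^m,\R^m\setminus\{0\})$, and $E'$ takes the value $x$.
\end{proof}

\section{CC distances of continuous structures and their limits}\label{sec:limits}

In this section we prove Theorem~\ref{main}. We first collect standard facts on trajectories and flows. We then deduce the equicontinuity of the distances from Corollary~\ref{stable} and pass to the limit. We identify $\E$ with $\R^k$, with basis $e_1,\dots,e_k$, and fix an auxiliary Riemannian metric on $M$. As in \cite[Section 3.2]{ALN}, every trajectory can be reparametrized so that $N(\gamma,u)$ is constant.

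\subsection{Trajectories and flows}

\begin{lemma}\label{ode}
Let $(\f_n,N_n)\to(\f,N)$.
\begin{enumerate}[label=(\roman*)]
\item If $K'$ is a compact neighborhood of a compact set $K$, there is $\delta>0$ such that, for large $n$, every $\f_n$-trajectory of length at most $\delta$ that meets $K$ lies in $K'$.
\item Let $\gamma_n$ be $\f_n$-trajectories in a fixed compact set, with controls $u_n$ bounded in $L^\infty$. Along a subsequence, $u_n\to u$ weakly* and $\gamma_n$ converges uniformly to an $\f$-trajectory with control $u$. Its length is at most the lower limit of the lengths.
\item Let $\gamma$ be an $\f$-trajectory with control $u$ that is, on every interval $[0,\tau]$, the only solution with this control and initial point. If $u_n\to u$ weakly* and $p_n\to\gamma(0)$, then for large $n$ there are $\f_n$-trajectories from $p_n$ with control $u_n$. Any such trajectories converge uniformly to $\gamma$.
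\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from a uniform bound $|\f_n(x)v|\le CN_n(x,v)$ on $K'$.

For (ii), embed $M$ in a Euclidean space and use the Arzel\`a--Ascoli theorem. Since $\f_n(\gamma_n)\to\f(\gamma)$ uniformly, we can pass to the limit in the integral equation. Moreover $\int N_n(\gamma_n,u_n)-\int N(\gamma,u_n)\to0$, and the convex functional $v\mapsto\int N(\gamma,v)$ is weakly lower semicontinuous on $L^1$.

For (iii), Carath\'eodory's theorem gives solutions until they reach the boundary of a fixed compact neighborhood of $\gamma$. Stop them there. By (ii) and uniqueness, every limit of the stopped curves coincides with $\gamma$ up to the limit of the stopping times. So for large $n$ the boundary is not reached, and the curves converge to $\gamma$.
\end{proof}

\begin{lemma}\label{cutoff}
If $X$ is uniquely integrable and $\chi\in C_c^\infty(M;[0,1])$, then $\chi X$ is uniquely integrable.
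\end{lemma}

\begin{proof}
An integral curve $\gamma$ of $\chi X$ has the form $\eta\circ\tau$, where $\tau(t)=\int_0^t\chi(\gamma)$ and $\eta$ is the integral curve of $X$ from $\gamma(0)$. As $\eta$ is $C^1$, the equation $\tau'=\chi(\eta(\tau))$ is locally Lipschitz and determines $\tau$.
\end{proof}

Let $G:=\R*\dots*\R$ be the free product of $k$ copies of $\R$. Give it the finest group topology for which the $k$ inclusions are continuous. Then a homomorphism from $G$ to a topological group is continuous as soon as it is continuous on each factor. A family $Y=(Y_1,\dots,Y_k)$ of compactly supported, uniquely integrable continuous fields defines an action of $G$ through its flows. We denote the orbit map of $o$ by $E^Y$.

\begin{lemma}\label{group}
This action is continuous. If such families $Y^n$ converge uniformly to $Y$ and have supports in a common compact set, then $E^{Y^n}\to E^Y$ uniformly on compact subsets of $G$.
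\end{lemma}

\begin{proof}
Let $K$ be a compact set containing $o$ and all the supports, and put $Y^\infty:=Y$. By Lemma~\ref{ode}(iii), for each $i$ the flows of the fields $Y^n_i$ form a continuous flow on the compact metrizable space $S:=(\N\cup\{\infty\})\times K$. The resulting homomorphism from $G$ to $\mathrm{Homeo}(S)$, with the uniform topology, is therefore continuous. Both statements follow.
\end{proof}

\subsection{Equicontinuity}

In this subsection $\hat\f$ has uniqueness and is topologically non-holonomic. We set $X_i:=\hat\f(\cdot)e_i$ and write $\Phi_i^s$ for its local flow.

\begin{lemma}\label{invariant}
Let $A\subset M$ be locally closed. Suppose that, for every $x\in A$ and every $i$, we have $\Phi_i^s(x)\in A$ for all small $|s|$. Then $A$ is open.
\end{lemma}

\begin{proof}
Let $x\in A$, and choose a connected open set $W\ni x$ in which $A\cap W$ is closed. A flow line of $X_i$ in $W$ that meets $A$ lies in $A$, because the set of times spent in $A$ is open and closed.

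Every control is a weak* limit of step functions with values in $\{\pm Ce_1,\dots,\pm Ce_k\}$, for a large constant $C$. By Lemma~\ref{ode}(iii), every trajectory in $W$ from $x$ is thus a uniform limit of concatenations of flow lines in $W$ from $x$. So it lies in $A$. The end points of these trajectories are dense in $W$, hence $W\subset A$.
\end{proof}

\begin{proposition}\label{equi}
Let $(\f_n,N_n)\to(\hat\f,\hat N)$. For all $o\in M$ and $\eps>0$ there are a neighborhood $V$ of $o$ and $n_0\in\N$ such that $d_n(o,x)\le\eps$ for all $x\in V$ and $n\ge n_0$.
\end{proposition}

\begin{proof}
Choose $\chi\in C^\infty_c(M;[0,1])$ with $\chi(o)>0$, and let $K$ be a compact neighborhood of $\spt\chi$. By Lemmas~\ref{cutoff} and~\ref{group}, the fields $Y_i:=\chi X_i$ define a continuous action of $G$ on the manifold $\{\chi>0\}$. Let $G_t$ be the set of products of elements $\tau_1,\dots,\tau_j$ of the factors with $|\tau_1|+\dots+|\tau_j|<t$. Scaling the $\tau$'s shows that $G_t$ is path-connected, and $(G_t)$ is a filtration. Condition \eqref{T} holds by Lemma~\ref{invariant}.

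Fix $\delta>0$. By Corollary~\ref{stable} and Lemma~\ref{group}, there are a neighborhood $V$ of $o$ and $\eta>0$ such that $V\subset E^{Y'}(G_\delta)$ for every smooth family $Y'$ supported in $K$ with $\|Y'-Y\|_\infty<\eta$. Thus every $x\in V$ is the end point of a curve with
\begin{equation}\label{curve}
\gamma(0)=o,\qquad\gamma'=\sum_iu_iY'_i(\gamma),\qquad\sum_i|u_i|\le\delta\quad\text{a.e.\ on }[0,1].
\end{equation}
By smooth approximation and Lemma~\ref{ode}(ii), the same is true for every continuous family $Y'$ supported in $\spt\chi$ with $\|Y'-Y\|_\infty<\eta$.

For large $n$, this applies to $Y'_i=\chi\f_n(\cdot)e_i$. The curve in \eqref{curve} then stays in $\spt\chi$ and is an $\f_n$-trajectory with control $\chi(\gamma)u$. Its length is at most $L\delta$, where
\[
L:=\sup\{N_n(p,e_i):p\in\spt\chi,\ n\in\N,\ i\le k\}<\infty.
\]
Since $L$ does not depend on $\delta$, we can take $\delta=\eps/L$.
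\end{proof}

\subsection{Limits of CC distances}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Equivalence of (a) and (b).}
By Lemma~\ref{ode}(i), every neighborhood of a point contains a $d$-ball around it. If (a) holds, Proposition~\ref{equi} for the constant sequence gives the converse inclusion. The sets $\{d(p,\cdot)<\infty\}$ are then open and partition $M$, so $d$ is finite.

If (b) holds and $W$ is open, Lemma~\ref{ode}(i) shows that every point of $W$ can be joined to all nearby points by trajectories in $W$. When $W$ is connected, any two of its points can therefore be joined in $W$. This gives (a).

\smallskip
\emph{Item (i), assuming (a) and (b).}
Let $\gamma$ be an $\hat\f$-trajectory from $p$ to $q$. By Lemma~\ref{ode}(iii), there are $\f_n$-trajectories $\gamma_n$ from $p_n$, with the same control, that converge uniformly to $\gamma$. Their lengths converge to the length of $\gamma$. By Proposition~\ref{equi},
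\[
d_n(\gamma_n(1),q_n)\le d_n(\gamma_n(1),q)+d_n(q,q_n)\to0.
\]
This proves the upper bound.

For the lower bound, pass to a subsequence along which $d_n(p_n,q_n)$ tends to its lower limit $\ell$. Take constant-speed $\f_n$-trajectories from $p_n$ to $q_n$ with lengths tending to $\ell$. Let $\varphi$ be $1$-Lipschitz for $d$ and locally constant outside a compact set $K$. Take $K'$ and $\delta$ as in Lemma~\ref{ode}(i), and cut each trajectory into $J>\ell/\delta$ pieces of equal length. Along a further subsequence, for each $j$, the $j$-th piece either misses $K$ for all $n$ or meets $K$ for all $n$.

In the first case $\varphi$ is constant on the piece. In the second case the pieces lie in $K'$ and have bounded controls, so they subconverge to an $\hat\f$-trajectory of length at most $\ell/J$. As $\varphi$ is continuous, its increment along them is at most $\ell/J+o(1)$ in absolute value. Summing over $j$ gives $|\varphi(p)-\varphi(q)|\le\ell$.

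\smallskip
\emph{(b) implies (c).}
By (i) and the continuity of $d$, we have $d_n\to d$ uniformly on every compact subset of $M\times M$ on which $d^*=d$. Testing with $\varphi=\min\{d(p,\cdot),d(p,q)\}$ shows that
\begin{equation}\label{ball}
d^*(p,q)=d(p,q)\quad\text{if the closed ball }\bar B_d(p,d(p,q))\text{ is compact.}
\end{equation}
Given $o$, choose $R>0$ such that $\bar B_d(o,3R)$ is compact. Then $U=\bar B_d(o,R)$ works.

\smallskip
\emph{(c) implies (b).}
Fix $o\in M$. If $\hat\f(o)=0$, uniqueness forces every trajectory from $o$ to be constant, against the finiteness of $d$. So there are points $p_j\ne o$ with $p_j\to o$ and $d(o,p_j)\to0$.

Suppose that $q_n\to o$ and $d(o,q_n)\ge\eps>0$. Choosing $n_j$ large, we find diffeomorphisms $\psi_j$, supported in a fixed compact set and converging to the identity in $C^1$, with $\psi_j(q_{n_j})=o$ and $\psi_j(p_j)=p_j$. The push-forwards of $(\hat\f,\hat N)$ by $\psi_j$ converge to $(\hat\f,\hat N)$, and their distances satisfy
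\[
d_j(o,p_j)=d(q_{n_j},p_j)\ge\eps-d(o,p_j).
\]
This contradicts (c). Hence $d(o,q)\to0$ as $q\to o$, and (b) follows.

\smallskip
\emph{Item (ii).}
Sufficiency was shown above. For necessity, fix $p,q\in M$ and take $\chi_n\in C_c(M;[0,1])$ equal to $1$ on an exhausting sequence of compact sets. Let $\varphi_n(x)$ be the infimum of $\int\chi_n(\gamma)\hat N(\gamma,u)$ over the $\hat\f$-trajectories from $p$ to $x$. This function is $1$-Lipschitz for $d$. By (b) and Lemma~\ref{ode}(i), it is locally constant outside $\spt\chi_n$. Hence $\varphi_n(q)\le d^*(p,q)$.

Choose a trajectory realizing $\varphi_n(q)$ up to $1/n$, and then $\eps_n\in(0,1/n)$ such that $\eps_n$ times its length is at most $1/n$. With $\f_n:=\hat\f$ and $N_n:=(\chi_n+\eps_n)\hat N\to\hat N$, we get $d_n(p,q)\le d^*(p,q)+2/n$. So convergence to $d(p,q)$ forces $d^*(p,q)=d(p,q)$.

\smallskip
\emph{Item (iii).}
A complete locally compact length space is boundedly compact, see \cite[Section 2.5]{BBI}. So $d^*=d$ by \eqref{ball}. Given $R>0$, for large $n$ we have $d_n(x,\cdot)>R$ on the compact set $\{d(x,\cdot)=R+1\}$. Since trajectories are continuous, $B_{d_n}(x,R)\subset B_d(x,R+1)$. On the latter ball $d_n\to d$ uniformly, so the identity map gives pointed Gromov--Hausdorff convergence.
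\end{proof}

\section{Examples}\label{sec:examples}

We first determine the moduli of continuity for which the main theorem holds. We then compare its hypothesis with that of \cite{ALN}, and finally we prove Theorem~\ref{control} and Corollary~\ref{access}.

\subsection{Non-Lipschitz and incomplete structures}

Let $\omega:[0,\infty)\to[0,\infty)$ be continuous, concave and increasing, with $\omega(0)=0$. A structure is \emph{$\omega$-continuous} if it satisfies $|\f(x)-\f(y)|\le C\omega(|x-y|)$ locally in charts.

\begin{proposition}\label{osgood}
The implication (b)$\Rightarrow$(c) of Theorem~\ref{main} holds for all $\omega$-continuous structures, with no further assumption, if and only if $\int_0^1dr/\omega(r)=\infty$.
\end{proposition}

\begin{proof}
If the integral diverges, Osgood's criterion gives uniqueness. Suppose that it converges. On $\R^3$, with the Euclidean norm on the controls, consider the $\omega$-continuous fields
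\[
X=\partial_x,\qquad Y=\partial_y+x\,\omega(|z|)\,\partial_z.
\]
The inverse $\lambda$ of $z\mapsto\int_0^zds/\omega(|s|)$ is a $C^1$ homeomorphism of $\R$ with $\lambda'=\omega(|\lambda|)$. The homeomorphism $(x,y,\zeta)\mapsto(x,y,\lambda(\zeta))$ sends trajectories of the Heisenberg fields $\partial_x$, $\partial_y+x\partial_\zeta$ to trajectories of $X,Y$ with the same controls. Hence (b) holds.

Now approximate $\omega(|z|)$, uniformly on compact sets, by smooth functions of $z$ that vanish near $0$. No trajectory of the approximating structures crosses $\{z=0\}$, so (c) fails.
\end{proof}

\begin{remark}
Uniqueness can hold for reasons other than regularity. The structures of \cite{EL} on $\R^m$, $m\ge3$, are given by $\partial_1$ and $\sum_{i=2}^ma(x_1)^{i-2}\partial_i$, with $a$ continuous. They have uniqueness: the control determines $x_1$, and then the other coordinates by integration. It is shown in \cite{EL} that (b) holds if $a$ is nonconstant on every interval. Trajectories of bounded length from a given point stay bounded, so the distance is then complete. By Theorem~\ref{main}, these distances are stable under arbitrary uniform perturbations, with no condition on oscillations.
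\end{remark}

\begin{remark}
The condition $d^*=d$ is strictly weaker than completeness. It holds on the Euclidean $\R^2\setminus\{0\}$: compose $\min\{|\cdot-p|,|q-p|\}$ with a $1$-Lipschitz function that is constant on a short interval around the value at the origin and has slope one elsewhere. It fails on the open unit disc, where $d^*(p,q)\le2-|p|-|q|$.
\end{remark}

\subsection{Lipschitz structures}

The next proof adapts Krener's induction \cite{Kr}, with currents \cite[Section 4.1]{Fe} in place of submanifolds.

\begin{proposition}\label{lip}
A locally Lipschitz structure is topologically non-holonomic if and only if it is essentially non-holonomic in the sense of \cite[Definition 1.3]{ALN}.
\end{proposition}

\begin{proof}
An essentially non-holonomic structure satisfies (b) by \cite[Theorem 1.4]{ALN}, hence (a). Conversely, assume (a), fix $o\in M$ and a small $T>0$, and work in a chart. For $j=0,\dots,m$, we find a Lipschitz map
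\[
\phi(t)=\Phi^{t_j}_{i_j}\circ\dots\circ\Phi^{t_1}_{i_1}(o)
\]
that is differentiable, with rank $j$, at some $\hat t$ with $|\hat t|_1<T$. For $j=m$, such a map has degree $\pm1$ on small balls around $\hat t$, as required. The case $j=0$ is trivial.

Given $\phi$ with $j<m$, choose a linear $\pi:\R^m\to\R^j$ with $\pi\circ D\phi(\hat t)=\mathrm{id}$. On a small closed ball $B$ around $\hat t$, the map $\pi\circ\phi$ omits the value $\pi(\phi(\hat t))$ on $\partial B$ and has degree one at that value. Hence, for the current $S:=\phi_\#[B]$, the locally closed set $A:=\spt S\setminus\phi(\partial B)$ is nonempty. (For $j=0$, take $A=\{o\}$.) It has measure zero because $j<m$.

Put $\psi_i(t,s):=\Phi^s_i(\phi(t))$, for $t\in B$ and $s$ in a small interval around $0$. Suppose that every $\psi_i$ has rank at most $j$ almost everywhere. Then $(\psi_i)_\#[B\times[0,s]]=0$. Taking boundaries, we see that $(\Phi_i^s)_\#S-S$ is supported in $\psi_i(\partial B\times[0,s])$.

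If $x\in A$ and $|s|$ is small, the point $\Phi^s_i(x)$ lies outside this set. It belongs to $\spt(\Phi_i^s)_\#S$, since $\Phi^s_i$ is bi-Lipschitz. Hence it belongs to $A$. By Lemma~\ref{invariant}, $A$ is open, a contradiction. So, by Rademacher's theorem, some $\psi_i$ is differentiable with rank $j+1$ at a point near $(\hat t,0)$.
\end{proof}

\subsection{Controllability and accessibility}

Here we apply Theorem~\ref{degree} with a different filtration. Condition \eqref{T} is checked by the Baire argument familiar from Effros' theorem \cite{Ef}.

\begin{proof}[Proof of Theorem~\ref{control}]
Let $G$ act through the flows of the $X_i$. Let $\|g\|$ be the largest Riemannian distance between $x$ and $gx$, for $x\in M$. This function is continuous, symmetric and subadditive. So the path components $G_t$ of $1$ in $\{\|g\|<t\}$ form a filtration.

The group $G$ is the union of the images of countably many continuous word maps $w:\R^j\to G$. For each $p\in\R^j$, we have $w(p)^{-1}w(p')\in G_\eps$ for all $p'$ in a ball around $p$. Thus countably many left translates of $G_\eps$ cover $G$. By transitivity and Baire's theorem, $\overline{G_\eps x}$ contains a nonempty open set $O$, for any given $x$. Choose $g\in G_\eps$ with $gx\in O$. Then $g^{-1}O$ is a neighborhood of $x$ contained in $\overline{G_{2\eps}x}$. This proves \eqref{T}.

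By Corollary~\ref{stable} and Lemma~\ref{group}, every point has an open neighborhood that lies in a single orbit of each sufficiently close family $X'$. Finitely many of these neighborhoods cover $M$, and $M$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{access}]
We use the following standard facts \cite{BP,HPS}. The strong stable and unstable bundles of a partially hyperbolic diffeomorphism are continuous, and they vary continuously with the diffeomorphism in the $C^1$ topology. Each is tangent to a foliation with $C^1$ leaves, and every $C^1$ curve tangent to the bundle lies in a leaf. Accessibility means that any two points are joined by a finite concatenation of paths in these leaves.

Cover $M$ by finitely many charts, with coordinates $(x,y)$, in which the stable bundle projects isomorphically onto the $x$-space. In each chart, let $X_i$ be the stable vector field that projects to $\partial_{x_i}$. Its integral curves stay in leaves, which are locally graphs over the $x$-space. So $X_i$ is uniquely integrable.

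Multiply these fields by a smooth partition of unity subordinate to the charts. By Lemma~\ref{cutoff}, we get finitely many uniquely integrable fields on $M$. Their orbits lie in stable leaves. They are open in the leaves, since locally the flows follow the lifts of the coordinate lines. Hence the orbits are exactly the stable leaves.

Do the same for the unstable bundle. Accessibility is then equivalent to transitivity of the group generated by all these flows. For a $C^1$-close diffeomorphism, the same charts and partitions of unity give uniformly close fields, and Theorem~\ref{control} applies.
\end{proof}

\end{document}
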